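\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\cat}{cat}
\def\co{\colon}
\def\Z{\mathbb{Z}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[]{The Lusternik-Schnirelmann category can drop under connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the formula $\cat(M\sharp N)=\max\{\cat M,\cat N\}$, stated by Dranishnikov and Sadykov for all closed manifolds, is false: there are simply connected $24$-manifolds with $\cat M=4$ and $\cat(M\sharp N)=3$. We give a short proof of the formula in a range of dimensions.
\end{abstract}

\section{Introduction}

A space $X$ has \emph{Lusternik-Schnirelmann category} $\cat X\le k$ if it is a union of $k+1$ open sets whose inclusions into $X$ are null-homotopic. The invariant comes from the calculus of variations: a smooth function on a closed manifold $M$ has more than $\cat M$ critical points~\cite{CLOT}.

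The category is sensitive to unstable homotopy groups of spheres. Iwase~\cite{Iw} used this to find sphere bundles over spheres whose category does not grow after multiplication by a sphere. Connected sums were expected to behave better, and to satisfy
\begin{equation}\label{formula}
\cat(M\sharp N)=\max\{\cat M,\cat N\}.
\end{equation}
By the work of Newton~\cite{Ne} and Dranishnikov~\cite{Dr15}, the left side either equals the right side or is less by one. Dranishnikov and Sadykov stated~\eqref{formula} as a theorem, first for orientable manifolds~\cite{DS19} and then for all closed manifolds~\cite{DS20}.

This note began as a search for a simpler proof of the theorem of~\cite{DS20}. We do not prove that theorem at full strength, because it is false. Our main result is a counterexample.

\begin{theorem}\label{main}
There are closed simply connected smooth manifolds $M$ and $N$ of dimension $24$ with
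\[
\cat M=4,\qquad \cat N=2,\qquad \cat(M\sharp N)=3.
\]
\end{theorem}

Rudyak~\cite{Ru} conjectured that a degree one map between closed orientable manifolds cannot raise the category. The collapse $M\sharp N\to M$ has degree one, so we obtain:

\begin{corollary}
Rudyak's conjecture is false.
\end{corollary}

The following part of~\eqref{formula} survives and has a short proof. No orientability is assumed.

\begin{theorem}\label{true}
Let $M$ and $N$ be closed connected $n$-manifolds, and let $c=\max\{\cat M,\cat N\}$.

(1) We have $c-1\le\cat(M\sharp N)\le c$.

(2) If $M$ and $N$ are $(r-1)$-connected PL manifolds, $r\ge1$, and $n\le(2c-1)r-3$, then $\cat(M\sharp N)=c$.
\end{theorem}

Part (1) is the result of Newton and Dranishnikov, reproved here because we use it. Part (2) applies Singhof's idea~\cite{Si} of engulfing categorical sets in balls.

The manifold $M$ of Theorem~\ref{main} is the product of $S^2$ with one of the bundles studied by Iwase, and the equality $\cat M=4$ is a case of his results~\cite{Iw}. Iwase's manifolds were proposed as a source of counterexamples to Rudyak's conjecture in~\cite{Dr22}, by way of products. The new point here is a cancellation. The obstruction to $\cat M\le3$ is a composition $a\circ\nu$, where $a$ dies under suspension. The top cell of $N$ is attached to a sphere by $\nu$, and altering that sphere by $a$ cancels the obstruction. The steps of~\cite{DS19,DS20} that overlook this are identified in Section~\ref{gap}.

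\section{Lusternik-Schnirelmann category}

All spaces have the homotopy type of CW complexes. We use the following standard facts~\cite{CLOT}. A suspension has category at most $1$. Attaching a family of cones to a connected space raises its category by at most $1$. The category of a wedge is the maximum of the categories of its summands. A closed manifold has category $1$ exactly when it is a homotopy sphere.

\subsection{Ganea fibrations}
For a map $g\co Y\to X$ we write $\cat g\le k$ if $Y$ is covered by $k+1$ open sets on which $g$ is null-homotopic. This holds whenever $g$ factors through a space of category at most $k$. For connected $X$, the Ganea fibration $G_kX\to X$ is the fiberwise join of $k+1$ copies of the path fibration. Its fiber is the join $*^{k+1}\Omega X$. By the theorem of Ganea and Schwarz, $\cat g\le k$ if and only if $g$ lifts to $G_kX$; see~\cite{CLOT}.

An \emph{$s$-equivalence} is a map that is bijective on $\pi_i$ for $i<s$ and surjective on $\pi_s$. The next lemma is the argument used in~\cite{Ne,DS19} for the upper bound.

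\begin{lemma}\label{lift}
Let $X$ be a connected complex of dimension at most $n$, where $n\ge3$, and let $g\co X\to Y$ be an $(n-1)$-equivalence. If $\cat g\le k$ and $k\ge2$, then $\cat X\le k$.
\end{lemma}

\begin{proof}
Replace $\Omega g$ by an inclusion $A\subset B$ of complexes whose relative cells have dimension at least $n-1$. The induced map of Ganea fibers is equivalent to the inclusion $\Sigma^kA^{\wedge(k+1)}\subset\Sigma^kB^{\wedge(k+1)}$, whose relative cells have dimension at least $n-1+k\ge n+1$. Hence the map $G_kX\to g^*G_kY$ over $X$ is an $n$-equivalence. A lift of $g$ is a section of $g^*G_kY$. Since $\dim X\le n$, this section lifts up to homotopy to $G_kX$. Thus the identity of $X$ lifts to $G_kX$.
\end{proof}

\subsection{The reduced diagonal}
Let $\Delta_m\co X\to X^{\wedge m}$ be the diagonal map into the smash power. If $\cat X<m$, then $\Delta_m$ is null-homotopic~\cite{CLOT}. Let $\eta\co S^3\to S^2$ be the Hopf map. The following computation is classical~\cite{BH,BS}.

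\begin{lemma}\label{diag}
Let $\beta\co S^t\to S^3$ be a suspension, and let $Q=S^2\cup_{\eta\beta}e^{t+1}$. Then $\Delta_2\co Q\to Q\wedge Q$ is homotopic to the composition
\[
Q\longrightarrow Q/S^2=S^{t+1}\xrightarrow{\ \pm\Sigma\beta\ }S^2\wedge S^2\subset Q\wedge Q .
\]
\end{lemma}

\begin{proof}
A null-homotopy of $\Delta_2\co S^1\to S^1\wedge S^1$ gives one for every suspension $\Sigma A$, naturally in $A$. So for $f\co\Sigma A\to S^2$ the map $(f\wedge f)\Delta_2=\Delta_2f$ has two null-homotopies, one from $\Sigma A$ and one from $S^2$. Together they form a map $\lambda(f)\co\Sigma^2A\to S^2\wedge S^2$. By naturality, $\lambda(f\circ\Sigma g)=\lambda(f)\circ\Sigma^2g$.

Consider $\Delta_2$ on the mapping cone $C_f$. On the cone $C\Sigma A$ it factors through the contractible space $C\Sigma A\wedge C\Sigma A$. Hence, keeping the base of the cone fixed, we may replace it there by the first null-homotopy. Applying the second one on $S^2$, we deform $\Delta_2$ to the collapse $C_f\to\Sigma^2A$ followed by $\lambda(f)$. For $f=\eta$ we have $C_f=\mathbb{C}P^2$, and the cup square shows that $\lambda(\eta)$ has degree $\pm1$. Therefore $\lambda(\eta\beta)=\pm\Sigma\beta$.
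\end{proof}

\section{Connected sums}

In this section we prove Theorem~\ref{true}. Write $M^\bullet$ for $M$ with an open ball removed, so that $X=M\sharp N$ is the union of $M^\bullet$ and $N^\bullet$. Formula~\eqref{formula} is classical for $n\le2$. It also holds when $c=1$ or $\cat X=1$, because $X$ is a homotopy sphere if and only if both $M$ and $N$ are. We therefore assume that $n\ge3$, $c\ge2$ and $\cat X\ge2$.

\subsection{The two inequalities}

\begin{lemma}\label{ball}
If $X\setminus N^\bullet$ is covered by $m$ open sets contractible in $X$, then $\cat M\le m$.
\end{lemma}

\begin{proof}
The collapse $X\to X/N^\bullet=M$ identifies $X\setminus N^\bullet$ with the complement of a point in $M$. So this complement is covered by $m$ open sets contractible in $M$. Add an open ball around the point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{true}(1)]
Lemma~\ref{ball} gives $\cat M\le\cat X+1$, and the same holds for $N$. Up to homotopy, $M\vee N$ is obtained from $X$ by attaching an $n$-cell along the neck. Thus $X\to M\vee N$ is an $(n-1)$-equivalence into a space of category $c$. By Lemma~\ref{lift}, $\cat X\le c$.
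\end{proof}

\subsection{Manifolds of large category}
We use the Stallings-Zeeman engulfing theorem~\cite{HZ}: \emph{in a closed $(r-1)$-connected PL $n$-manifold, a compact subpolyhedron of dimension $d$ with null-homotopic inclusion lies in a PL ball, provided that $d\le n-3$ and $2d\le n+r-3$.}

\begin{proof}[Proof of Theorem~\ref{true}(2)]
Put $k=c-1$ and suppose that $\cat X\le k$. Then $k\ge2$ and $3\le n\le(2k+1)r-3$, which forces $kr\ge3$. Write $X=U\cup V$, where $U$ is open and contractible in $X$, and $V$ is a union of $k$ such sets. Triangulate $X$ so finely that each simplex lies in $U$ or in $V$.

The fibration $G_{k-1}X\to X$ has a section over the union of the simplices contained in $V$. Since $X$ is $(r-1)$-connected, the fiber $*^k\Omega X$ is $(kr-2)$-connected. So the section extends over the subcomplex $L$ obtained by adding the $(kr-1)$-skeleton of $X$.

Let $K$ be the subcomplex of the barycentric subdivision spanned by the barycenters of the simplices not in $L$. Then $K\subset U$ and $\dim K\le n-kr$. Moreover, $X\setminus K$ deformation retracts to $L$, so it is covered by $k$ open sets contractible in $X$.

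The engulfing theorem applies with $d=n-kr$, so $K$ lies in a ball. An ambient isotopy then moves $K$ into $N^\bullet$, and Lemma~\ref{ball} gives $\cat M\le k$. By symmetry $\cat N\le k$. This contradicts $c=k+1$.
\end{proof}

\section{Sphere bundles}

\subsection{Two homotopy classes}
We use Toda's notation for $2$-primary homotopy groups of spheres~\cite{To}, where a subscript indicates the target sphere. Put
\[
\beta=\eta_3\bar\varepsilon_4\in\pi_{19}(S^3),\qquad
a=\nu_7\sigma_{10}\nu_{17}\in\pi_{20}(S^7).
\]
The next lemma contains all that we need to know about these classes.

\begin{lemma}\label{toda}
The classes $\beta$ and $a$ are suspensions, and
\[
2\beta=0,\qquad \Sigma^5\beta\ne0,\qquad \Sigma^4\beta=a\circ\nu_{20},\qquad \Sigma^2a=0 .
\]
\end{lemma}

\begin{proof}
We have $\beta=\Sigma(\eta_2\bar\varepsilon_3)$ and $a=\Sigma(\nu_6\sigma_9\nu_{16})$. By~\cite[Theorem 12.6]{To}, the classes $\eta_m\bar\varepsilon_{m+1}$ have order exactly $2$ for $3\le m\le8$. This gives the first two relations. The third is the double suspension of the relation $\eta_5\bar\varepsilon_6=\nu_5\sigma_8\nu_{15}^2$ of~\cite[Lemma 12.10]{To}. Finally, by~\cite[(7.19), Lemma 5.14, Proposition 5.11]{To},
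\[
\sigma'\nu_{14}=x\nu_7\sigma_{10}\ \ (x\text{ odd}),\qquad \Sigma^2\sigma'=2\sigma_9,\qquad 2\nu_{16}^2=0.
\]
Hence $x\Sigma^2a=2\sigma_9\nu_{16}^2=0$, and so $\Sigma^2a=0$.
\end{proof}

\begin{remark}
The inequality $\Sigma^5\beta\ne0$ can be checked against the orders of the groups. In the $2$-local EHP sequence
\[
\pi_{26}(S^{17})\longrightarrow\pi_{24}(S^8)\longrightarrow\pi_{25}(S^9)
\]
the groups have orders $2^3$, $2^7$ and $2^4$, so the first map is injective. It sends $\nu_{17}^3\neq0$ to $\pm(2\sigma_8-\Sigma\sigma')\nu_{15}^3=\Sigma(a\nu_{20})=\Sigma^5\beta$.
\end{remark}

\subsection{The manifold $M$}
Represent $\beta$ by the suspension of a map. The group $S^3$ acts on $S^2=S^3/S^1$, and the orbit map of the base point is $\eta$. Let $D_+$ and $D_-$ be two $20$-discs, and let
\[
E=(D_+\times S^2)\cup(D_-\times S^2),
\]
where $(x,v)\in\partial D_-\times S^2$ is glued to $(x,\beta(x)v)\in\partial D_+\times S^2$. This is an $S^2$-bundle $\pi\co E\to S^{20}$. It can be smoothed, since $\beta$ is homotopic to a smooth map. Define
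\[
M=E\times S^2=(D_+\times F)\cup(D_-\times F),
\]
where $F=S^2\times S^2$ and $S^3$ acts on the first factor of $F$. Then $M$ is a closed simply connected $24$-manifold.

\begin{prop}[cf.~\cite{Iw}]\label{lower}
We have $\cat M\ge4$.
\end{prop}

\begin{proof}
Projecting $D_+\times S^2$ onto $S^2$ shows that $E\simeq Q\cup e^{22}$, where $Q=S^2\cup_{\eta\beta}e^{20}$ and $\pi|_Q$ is the collapse of $S^2$. The cells of $E\wedge E$ outside $Q\wedge E$ have dimension at least $24$, so $\Delta_2\co E\to E\wedge E$ deforms into $Q\wedge E$. By Lemma~\ref{diag}, the map $\Delta_3=(\Delta_2\wedge1)\Delta_2$ is then homotopic to
\[
E\xrightarrow{\ (\pi\wedge1)\Delta_2\ }S^{20}\wedge E\xrightarrow{\ \Sigma\beta\wedge1\ }S^4\wedge E\subset E^{\wedge3}.
\]
Signs do not matter here, since $2\beta=0$. The first arrow deforms into the bottom sphere $S^{20}\wedge S^2$. It has degree $\pm1$ there, because by Poincar\'e duality the product of generators of $H^{20}(E)$ and $H^2(E)$ generates $H^{22}(E)$. It follows that the map
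\[
\delta\co M\longrightarrow E\wedge S^2\xrightarrow{\ \Delta_3\wedge1\ }E^{\wedge3}\wedge S^2
\]
is homotopic to
\[
M\xrightarrow{\ q\ }S^{24}\xrightarrow{\ \Sigma^5\beta\ }S^8\subset E^{\wedge3}\wedge S^2,
\]
where $q$ has degree $\pm1$ and $S^8$ is the bottom sphere.

Suppose that $\cat M\le3$. The map $\delta$ factors through $\Delta_4\co M\to M^{\wedge4}$, so it is null-homotopic. The cells of $E^{\wedge3}\wedge S^2$ outside $S^8$ have dimension at least $26$. Hence $\Sigma^5\beta\circ q$ is already null-homotopic in $S^8$. By the Hopf degree theorem we may take $q$ to be the composition of collapses
\[
M\longrightarrow M/(D_+\times F)=S^{20}\wedge F_+\xrightarrow{\ q'\ }S^{24},
\]
where $F_+$ is $F$ with a disjoint base point. Since $[\Sigma F,S^8]=0$, the Puppe sequence shows that $\Sigma^5\beta\circ q'$ is null-homotopic. But the suspension of $F$ splits as a wedge of spheres, so $q'$ has a right homotopy inverse. Thus $\Sigma^5\beta=0$, contrary to Lemma~\ref{toda}.
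\end{proof}

\subsection{A second cell structure}
Let $W=S^2\vee S^2\subset F$, so that $F=W\cup e^4$. We identify $M^\bullet$ with its deformation retract $(D_+\times F)\cup(D_-\times W)$. Then $M=M^\bullet\cup_\alpha e^{24}$ for some $\alpha\in\pi_{23}(M^\bullet)$.

\begin{prop}\label{model}
There are a simply connected space $P$ with $\cat P\le3$, a map $i\co S^7\to P$, and a homotopy equivalence $h\co M\to M'=P\cup_ie^8$ such that $h(M^\bullet)\subset P$ and
\[
h_*\alpha=i\circ\Sigma^4\beta\quad\text{in }\pi_{23}(P).
\]
In particular, $\cat M=4$.
\end{prop}

\begin{proof}
Let $C=S^3\cup_\beta e^{20}$, with characteristic map $\chi\co D_+\to C$. Define
\[
M'=(C\times F)\cup(D^4\times F),\qquad P=(C\times F)\cup(D^4\times W),
\]
where $(g,v)\in\partial D^4\times F$ is glued to $(g,gv)\in S^3\times F\subset C\times F$. Then $M'$ is obtained from $P$ by attaching the cell $D^4\times e^4$. Let $i$ be its attaching map.

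Let $\hat\beta\co D_-\to D^4$ be the cone on $\beta$. The maps $\chi\times1$ on $D_+\times F$ and $\hat\beta\times1$ on $D_-\times F$ respect the gluings, so they define $h\co M\to M'$. This map is the pushout of the homotopy equivalence $\hat\beta\times1$ along the cofibration $D_-\times F\subset M$. Hence it is a homotopy equivalence. Clearly $h(M^\bullet)\subset P$. On the top cell, $h$ is induced by $\hat\beta\times1\co D_-\times D^4\to D^4\times D^4$. The restriction of this map to the boundary spheres is the join $\beta*1_{S^3}=\pm\Sigma^4\beta$. Since $2\beta=0$, we get $h_*\alpha=i\circ\Sigma^4\beta$.

It remains to bound $\cat P$. Since $\beta$ is a suspension, $C=\Sigma A$ for some complex $A$. Filter $C\times F$ by
\[
K_1=C\vee W,\qquad K_2=(C\times W)\cup({*}\times F),\qquad K_3=C\times F.
\]
The space $K_1$ is a suspension. We obtain $K_2$ from $K_1$ by attaching cones on $A*S^1$, $A*S^1$ and $S^3$. We obtain $K_3$ from $K_2$ by attaching a cone on $A*S^3$. The $3$-skeleton of $K_3$ lies in $K_1$, and its $5$-skeleton lies in $K_2$.

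Now $P=K_3\cup e^4\cup e^6\cup e^6$. By cellular approximation we may assume, without changing the homotopy type, that the $4$-cell is attached to $K_1$ and the two $6$-cells are attached to $K_2\cup e^4$. Each inclusion in
\[
K_1\subset K_2\cup e^4\subset P
\]
is then an attachment of cones, so $\cat P\le3$. Therefore $\cat M=\cat M'\le4$, and equality holds by Proposition~\ref{lower}.
\end{proof}

\subsection{The manifold $N$}
The homomorphism $J\co\pi_3(SO(20))\to\pi_{23}(S^{20})=\Z/24$ is onto. Choose a vector bundle $\xi$ of rank $20$ over $S^4$ with $J(\xi)=\nu_{20}$, and let $N$ be the sphere bundle of $\xi\oplus\mathbb{R}$. This is a closed simply connected $24$-manifold. The union of a fiber and a section is a deformation retract $S^{20}\vee S^4$ of $N^\bullet$. By James and Whitehead~\cite{JW}, the top cell of $N$ is attached to it by
\[
\omega=\pm[\iota_{20},\iota_4]\pm\iota_{20}\circ\nu_{20},
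\]
where $\iota_{20}$ and $\iota_4$ are the inclusions of the two spheres. Thus $N$ is a suspension with one cell attached. It is not a homotopy sphere, so $\cat N=2$.

\section{The counterexample}

\subsection{The cancellation}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $M$ and $N$ be as above, and let $X=M\sharp N$. We know that $\cat M=4$ and $\cat N=2$, so $\cat X\ge3$ by Theorem~\ref{true}(1). We show that $\cat X\le3$. Up to homotopy,
\[
X=X^\bullet\cup_{\alpha\pm\omega}e^{24},\qquad X^\bullet=M^\bullet\vee S^{20}\vee S^4 .
\]
With $P$, $h$ and $i$ as in Proposition~\ref{model}, define $u\co X^\bullet\to P\vee N$ by
\[
u|_{M^\bullet}=h,\qquad u|_{S^{20}}=\iota_{20}+i\circ a,\qquad u|_{S^4}=\iota_4 .
\]
The Whitehead product is bilinear, and composition with the suspension $\nu_{20}$ is additive. Since $\omega$ vanishes in $N$, we obtain
\[
u_*\omega=\pm[i\circ a,\iota_4]\pm i\circ a\circ\nu_{20}.
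\]
As $a$ is a suspension, naturality of the Whitehead product~\cite[Chapter X]{Wh} gives $[i\circ a,\iota_4]=\pm[i,\iota_4]\circ\Sigma^3a$. By Lemma~\ref{toda} this term is zero, and the other term is $i\circ\Sigma^4\beta$. By Proposition~\ref{model}, $u_*\alpha=i\circ\Sigma^4\beta$ as well. Since $2\beta=0$,
\[
u_*(\alpha\pm\omega)=0 .
\]
Hence $u$ extends over $X$. Let $g$ be the resulting composition
\[
X\longrightarrow P\vee N\subset M'\vee N .
\]
Then $\cat g\le\cat(P\vee N)\le3$.

The map $i$ is null-homotopic in $M'$. So $g|_{X^\bullet}$ is homotopic to the inclusion $X^\bullet\subset M\vee N$ followed by the homotopy equivalence $h\vee1$. Both $X$ and $M\vee N$ are obtained from $X^\bullet$ by attaching $24$-cells. Therefore $g$ is a $23$-equivalence, and Lemma~\ref{lift} gives $\cat X\le3$.
\end{proof}

\subsection{The earlier arguments}\label{gap}
The numbering below refers to the arXiv versions of the two papers.

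Proposition 7 of~\cite{DS20} considers a retraction $(\rho_E,\rho_B)$ of a fibration onto a subfibration, a section $\sigma$, and the projected section $\sigma'$. Its proof assumes that $\rho_E\sigma$ and $\sigma'\rho_B$ agree on homotopy groups. This already fails for the diagonal section of $S^2\times S^2\to S^2$ and the retraction onto one fiber. In the application to $M^\bullet\vee N^\bullet$, the map $\rho_E\sigma$ takes $N^\bullet$ into a Ganea fiber. The resulting map can be essential on $\partial N^\bullet$, and its contribution is omitted. In our example the term $i\circ a$ plays this role.

Lemma 10 of~\cite{DS19} infers, from the existence of some lift of $M\sharp N\to M$ to $G_kM$, that the obstruction to extending a particular partial lift vanishes. That inference is valid for a primary obstruction. A higher obstruction depends on the partial lift, and the two lifts need not agree on the lower skeleta of $N^\bullet$.

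Our cancellation relies on the nontrivial class $J(\xi)$, which suggests a question.

\begin{problem}
Does the inequality $\cat(M\sharp N)\ge\cat M$ hold whenever $N$ is stably parallelizable?
\end{problem}

\end{document}
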